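\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{nota}[theorem]{Notation}
\newtheorem{eg}[theorem]{Example}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Abb}{\mathbb A}
\newcommand{\Acal}{\mathcal A}
\newcommand{\Pcal}{\mathcal P}
\newcommand{\Wcal}{\mathcal W}
\newcommand{\g}{\mathfrak g}
\newcommand{\af}{\mathfrak a}
\newcommand{\hf}{\mathfrak h}
\newcommand{\kf}{\mathfrak k}
\newcommand{\zf}{\mathfrak z}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
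\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Id}{Id}

\begin{document}

\title[Dominated splitting in arbitrary dimension]{Global rigidity of higher rank lattice actions with dominated splitting in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a lattice in a simple Lie group of real rank at least two, acting smoothly on a closed manifold of any dimension and preserving a volume. Suppose that one element admits a dominated splitting. We prove that either one of the two bundles of the splitting contains a nonzero $\Gamma$-invariant subbundle, or the action is smoothly conjugate to an affine action on a double coset space $K\backslash H/\Lambda$. No uniform contraction is assumed, and zero Lyapunov exponents are allowed. It follows that all volume preserving weakly hyperbolic actions of $\Gamma$ are algebraic, and so are volume preserving actions of the ambient Lie group with a single Anosov element.
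\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns volume preserving actions of higher rank lattices that contain an element with a dominated splitting. Nothing is assumed about the dimension or the topology of the manifold. The manifolds on which groups act are closed and connected, smooth means $C^\infty$, and a volume is a smooth positive density. Here is a special case of the main theorem.

\begin{coro}\label{coro:intro}
Let $\Gamma$ be a lattice in $\SL(n,\R)$, $n\ge3$, and let $\alpha$ be a smooth volume preserving action of $\Gamma$ on a manifold $M$ of any dimension. Suppose that $\alpha(\gamma_0)$ admits a dominated splitting for some $\gamma_0\in\Gamma$. Then either $\Gamma$ preserves a nontrivial continuous splitting of $TM$, or $\alpha$ is smoothly conjugate to an affine action on a double coset space $K\backslash H/\Lambda$.
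\end{coro}

When $\dim M=n$ the first alternative cannot occur, and a theorem of Lee \cite{Lee} says that $M$ is a torus. In higher dimensions the models include nilmanifolds, and also compact quotients of semisimple groups, on which no element is Anosov.

Two problems motivate the paper.
\begin{enumerate}
\item Zimmer's cocycle superrigidity describes the derivative of a volume preserving action in a measurable frame. The blow-up examples of Katok and Lewis \cite{KL} show that the frame need not be continuous. One wants to know how little hyperbolicity rules this out.
\item Higher rank lattice actions with enough uniform hyperbolicity are expected to be algebraic; see \cite{Fis,Gor}. When no element is an Anosov diffeomorphism, the known results restrict the manifold or require a large family of partially hyperbolic elements.
\end{enumerate}

We recall the closest earlier work. Katok, Lewis and Zimmer \cite{KLZ} treated Anosov actions on $\mathbb T^n$ by comparing the measurable frame with the continuous stable and unstable bundles. Lee \cite{Lee} extended this comparison to dominated splittings. His theorem concerns lattices in $\SL(n,\R)$, $\mathrm{Sp}(2n,\R)$ and $\SO(n,n)$ acting in the dimension of the defining representation. There the comparison produces an Anosov element, and the manifold is identified by the theorems of Franks--Newhouse and Brin--Manning. Brown, Rodriguez Hertz and Wang \cite{BRHW} proved global rigidity of Anosov actions on nilmanifolds under a lifting condition. Lee and Sandfeldt \cite{LS} studied partially hyperbolic actions on $2$-step nilmanifolds.

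On arbitrary manifolds, Goetze and Spatzier \cite{GS} classified volume preserving Cartan actions. Damjanovi\'c, Spatzier, Vinhage and Xu \cite{DSVX} classified volume preserving accessible actions of higher rank semisimple Lie groups, assuming that a dense set of elements of a split Cartan subgroup is partially hyperbolic with a common center. Very recently, Lee and Maldonado \cite{LM} classified volume preserving lattice actions that contain an Anosov diffeomorphism. Rodriguez Hertz and Wang \cite{RHW} showed that ergodic volume preserving real-analytic actions are algebraic on an open dense set. Our theorem includes the smooth case of \cite{LM}.

\subsection{Statement of the main theorem}

\begin{nota}\label{nota}
$G$ is a connected linear Lie group with simple Lie algebra $\g$ of real rank at least two. The group $\Gamma$ is either a lattice in $G$ or $G$ itself. We fix a smooth action $\alpha$ of $\Gamma$ on a manifold $M$ of dimension $d$, preserving a volume $m$ of total mass one.
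\end{nota}

A \emph{dominated splitting} for a diffeomorphism $f$ is a continuous invariant splitting $TM=E\oplus F$ into nonzero bundles with the following property. There are $C,c>0$ such that $\|D_xf^nv\|\le Ce^{-cn}\|D_xf^nw\|$ for all $x\in M$, all $n\ge0$, and all unit vectors $v\in E_x$, $w\in F_x$.

Let $H$ be a connected Lie group and $\Lambda$ a cocompact lattice in $H$. A map of $H/\Lambda$ is \emph{affine} if it has the form $h\Lambda\mapsto h_0\Phi(h)\Lambda$, where $\Phi$ is an automorphism of $H$ preserving $\Lambda$. Let $K$ be a compact group of affine maps acting freely on $H/\Lambda$. We call $\alpha$ \emph{algebraic} if, for some such $H,\Lambda,K$, it is smoothly conjugate to an action on $K\backslash H/\Lambda$ in which every element is induced by an affine map normalizing $K$.

\begin{theorem}[Main theorem]\label{thm:main}
Let $G,\Gamma,M,\alpha$ be as in Notation \ref{nota}. Let $\gamma_1,\dots,\gamma_k\in\Gamma$, $k\ge1$, and suppose that $TM=E_j\oplus F_j$ is a dominated splitting for $\alpha(\gamma_j)$. Then at least one of the following holds.
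\begin{enumerate}
\item There is a $\Gamma$-invariant H\"older splitting $TM=B\oplus B'$ with $B\neq0$ such that, for each $j$, one of the bundles $E_j,F_j$ contains $B$ and the other is contained in $B'$.
\item The action $\alpha$ is algebraic.
\end{enumerate}
In particular, $\alpha$ is algebraic if one element has a dominated splitting neither of whose bundles contains a nonzero continuous $\Gamma$-invariant subbundle.
\end{theorem}

\begin{eg}
The last hypothesis holds for the action of $\Gamma$ by translations on $G/\Lambda$. For $G=\SO(p,q)^\circ$ it also holds on $\SO(p,q+1)^\circ/\Lambda$. Indeed, take $F$ to be the unstable bundle of a regular element, and note that every invariant subbundle carries exponents of both signs. In these examples every element has a zero exponent.
\end{eg}

\begin{eg}
Alternative (1) cannot be omitted. Let $\Gamma$ have finite index in $\SL(n,\Z)$, and take any volume preserving action on a manifold $X$, for instance a Katok--Lewis action. Let $\Gamma$ act on a torus $\mathbb T^N$ through the $l$-th symmetric power of $\Z^n$. Choose $\gamma\in\Gamma$ with a simple eigenvalue of largest modulus. For large $l$, the top eigenline of $\gamma$ dominates a complementary bundle in $T(\mathbb T^N\times X)$. So arbitrary actions occur as factors in case (1).
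\end{eg}

\subsection{Global rigidity of hyperbolic actions}

Following Margulis and Qian \cite{MQ}, call $\alpha$ \emph{weakly hyperbolic} if there are dominated splittings $E_j\oplus F_j$ for finitely many elements $\alpha(\gamma_j)$, such that $\alpha(\gamma_j)$ contracts $E_j$ uniformly and $\sum_jE_j=TM$. They proved local rigidity for homogeneous examples. Schmidt \cite{Sch} proved ergodicity, and studied semiconjugacies on tori.

When $\Gamma=G$, an element $a$ of a split Cartan subgroup $A$ is called \emph{Anosov} if $\alpha(a)$ is partially hyperbolic and its center bundle is tangent to the orbits of the centralizer $Z_G(A)$ \cite{DSVX}.

\begin{coro}\label{coro:main}
In the setting of Notation \ref{nota}, the action is algebraic in each of the following cases.
\begin{enumerate}
\item[(a)] The action is weakly hyperbolic.
\item[(b)] $\Gamma=G$, and there is one Anosov element.
\item[(c)] Some element has a dominated splitting $E\oplus F$, and almost everywhere its Lyapunov exponents are negative on $E$ and positive on $F$.
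\item[(d)] Some element has a dominated splitting, and $d$ is the least dimension of a nontrivial real representation of $\g$.
\end{enumerate}
\end{coro}

For simple groups, (b) removes the hypothesis of a dense set of Anosov elements from the classification of Anosov actions in \cite{DSVX}.

\begin{rmk}
We do not classify the actions in case (1) of Theorem \ref{thm:main}. These include algebraic actions with an invariant isometric direction, such as those on Heisenberg nilmanifolds. Also, we work in the $C^\infty$ category, so we do not recover the finite regularity statements of \cite{Lee,LM}.
\end{rmk}

\subsection{Organization of the paper}

Section \ref{sec:pre} lists the results that we quote, and Section \ref{sec:aux} contains elementary lemmas. In Section \ref{sec:main} we show that, outside case (1), the superrigidity representation acts smoothly on the tangent spaces and its compact part preserves a continuous metric. Section \ref{sec:rig} constructs the homogeneous space and proves the corollaries.

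The first step uses the algebra generated by the projections of the splittings. For Anosov actions this algebra appears in \cite{LM}, as a development of \cite{KLZ,Lee}. The proof in \cite{LM} then relies on uniform hyperbolicity, in particular on Butler's theorem \cite{But}. That tool is not available here. At the outset we do not know that any element contracts any bundle uniformly, and an Anosov element need not exist. We use two other arguments. Continuity comes from an overdetermined linear system satisfied by the measurable frame along Pesin stable manifolds. Smoothness comes from the wave front sets of a finite-dimensional $G$-module of multivector fields.

\section{Preliminaries}\label{sec:pre}

\subsection{Settings}

We replace $G$ by a finite cover and $\Gamma$ by its preimage, so that $G$ is the group of real points of a simply connected algebraic group. Then every finite-dimensional representation of $\g$ integrates to an algebraic representation of $G$.

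By the Borel density theorem, $\Gamma$ meets every nonempty Zariski open subset of $G$ in a Zariski dense set. In a finite-dimensional representation, $\Gamma$-invariant subspaces are therefore $G$-invariant. Moreover,
\begin{equation}\label{eq:bounded}
\text{a vector with bounded $\Gamma$-orbit is fixed by $G$.}
\end{equation}
Indeed, such vectors form a submodule on which $\Gamma$, and hence $G$, preserves an inner product.

\begin{theorem}[Prasad--Raghunathan \cite{PR}]
There are a split Cartan subgroup $A=\exp\af$ and an abelian subgroup $\Acal\subset\Gamma\cap Z_G(A)$ with the following property. Writing $Z_G(A)=L\times A$ with $L$ compact, the projection of $\Acal$ to $A$ is a lattice in $A$.
\end{theorem}

Weights are always restricted weights, that is, elements of $\af^*$. For $a\in\Acal$, we write $\lambda(a)$ for the value of $\lambda$ on the logarithm of the $A$-component of $a$. Every nonempty open cone in $\af$ contains such a logarithm.

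We write $\gamma x$ for $\alpha(\gamma)(x)$ and $D_x\gamma$ for its derivative, and we put $V=\R^d$. We fix a Riemannian metric and a finite atlas on $M$. Tangent spaces at nearby points are compared in these charts.

\subsection{Cocycle superrigidity}

\begin{theorem}[Zimmer's theorem, in the form of \cite{FM,FMW}]\label{thm:csr}
There are finitely many representations $\pi_\iota$ of $G$ on $V$, compact groups $K_\iota\subset\GL(V)$ centralizing $\pi_\iota(G)$, an invariant measurable function $x\mapsto\iota(x)$, and measurable isomorphisms $\sigma(x)\colon V\to T_xM$, such that for each $\gamma\in\Gamma$ and almost every $x$,
\[
D_x\gamma\,\sigma(x)\in\sigma(\gamma x)\,\pi_{\iota(x)}(\gamma)\,K_{\iota(x)}.
\]
\end{theorem}

We discard the indices that occur on null sets.

\subsection{Stable manifolds}

Let $f$ be a smooth diffeomorphism preserving $m$. If $u$ is measurable and $u\circ f-u$ is bounded, then $u(f^nx)=o(n)$ almost everywhere, by the ergodic theorem and recurrence.

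Suppose that the Lyapunov exponents of $f$ are almost everywhere constant, and let $-c<0$ not be one of them. We use the following facts from Pesin theory \cite{Rue,BP}.

\begin{enumerate}
\item[(P1)] For almost every $x$, the set
\[
W(x)=\{y:\limsup\tfrac1n\log d(f^nx,f^ny)<-c\}
\]
is a smoothly and injectively immersed Euclidean space. Its dimension is the number of exponents below $-c$. On its compact subsets, $d(f^nx,f^ny)$ and $\|D_yf^n|_{T_yW}\|$ are $O(e^{-cn})$.
\item[(P2)] There is a function $\epsilon>0$ with $\epsilon(f^nx)=e^{o(n)}$ such that the points $y$ satisfying $d(f^nx,f^ny)\le\epsilon(x)e^{-cn}$ for all $n\ge0$ lie in an embedded disc of $W(x)$.
\item[(P3)] Let $c$ be small, so that $W$ is the stable lamination. The conditional measures of $m$ on the plaques of a measurable partition subordinate to $W$ are equivalent to leaf volume. Their densities $\varrho$ satisfy
\[
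\frac{\varrho(y)}{\varrho(x)}=\lim_{n\to\infty}\frac{\Jac(D_yf^n|_{TW})}{\Jac(D_xf^n|_{TW})};
\]
see \cite[Section 6]{LY}.
\end{enumerate}

We also use standard facts from the uniform theory \cite{HPS,PS}. A dominated splitting $E\oplus F$ for $f$ is H\"older. If $F$ is uniformly expanded, then it is tangent to a foliation $\Wcal$ with uniformly smooth leaves. The conditional densities of $m$ are \emph{smooth along $\Wcal$}, by which we mean that their leafwise derivatives of each order are uniformly bounded. By the $C^r$ section theorem, the dominating bundle of any dominated splitting for $f$ is also smooth along $\Wcal$.

\section{Auxiliary lemmas}\label{sec:aux}

\subsection{The algebra of spectral projections}

\begin{lem}\label{lem:alg}
Let $\pi$ be a representation of $G$ on $V$. For $j=1,\dots,k$, let $P_j$ be the spectral projection of $\pi(\gamma_j)$ for the eigenvalues of modulus greater than some $r_j$. Let $\Abb$ be the unital algebra generated by the operators $\pi(g)P_j\pi(g)^{-1}$, $g\in G$.

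Then $\Abb$ is semisimple, and there is a unique linear map $\tau\colon\g\to[\Abb,\Abb]$ such that $[d\pi(X),b]=[\tau(X),b]$ for all $b\in\Abb$. It is a $G$-equivariant homomorphism of Lie algebras. On each irreducible submodule $U\subset V$, either all $P_j$ are scalar and $\tau=0$, or some $P_j$ is not scalar and $\tau=d\pi$.
\end{lem}

\begin{proof}
Each $P_j$ is a polynomial in $\pi(\gamma_j)$, so $\Abb$ preserves every submodule. The radical $J$ of $\Abb$ is nilpotent and $G$-invariant. For irreducible $U$, the space $JU$ is then a proper submodule, so it is zero. Hence $J=0$.

Derivations of $\Abb$ are inner, and $\Abb$ is the direct sum of its center and $[\Abb,\Abb]$. This gives $\tau$, and uniqueness shows that it is an equivariant homomorphism. The difference $\tau'=d\pi-\tau$ commutes with $\Abb$, so it is a representation of $\g$ commuting with $\tau$.

If all $P_j$ are scalar on $U$, then $[\Abb,\Abb]$ kills $U$. Suppose instead that some $P_j$ splits $U$ into a nonzero image $U^+$ and a nonzero kernel $U^-$. Suppose also, for a contradiction, that $\tau'\ne0$ on $U$.

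Let $Y\in\g$ be the logarithm of the hyperbolic part of $\gamma_j$, and let $\theta$ be the largest eigenvalue of $\ad Y$. Every eigenvalue of $d\pi(Y)$ on $U^+$ exceeds every eigenvalue on $U^-$. Both spaces are invariant under $\tau'(\g)$ and $\tau(Y)$.

The $\tau'$-isotypic components of $U$ are $G$-invariant, so there is only one. Thus $\tau'(Y)$ has the same set $\Xi$ of eigenvalues on every eigenspace of $\tau(Y)$ in $U^\pm$. Since $\g$ is simple, $\tau'$ is faithful on $U$, and therefore $\max\Xi-\min\Xi\ge\theta$.

The space $U^+$ is not $G$-invariant, so it is not $\tau(\g)$-invariant. Hence there are an eigenvector $X$ of $\ad Y$ and an eigenvector $v\in U^+$ of $\tau(Y)$ such that $\tau(X)v$ has a nonzero component in $U^-$. This gives eigenvalues $s^\pm$ of $\tau(Y)$ on $U^\pm$ with $s^-\ge s^+-\theta$. Now $s^++\min\Xi$ is an eigenvalue of $d\pi(Y)$ on $U^+$, and it does not exceed the eigenvalue $s^-+\max\Xi$ on $U^-$. This is the desired contradiction.
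\end{proof}

\subsection{Weights}

Superscripts denote weight spaces and components in them.

\begin{lem}\label{lem:window}
Let $U$ be a nontrivial irreducible $G$-module, and let $\chi\ne0$ be a weight of some $G$-module. Then there are linearly independent weights $\lambda,\lambda'$ of $U$ and $Y\in\af$ such that
\[
\lambda(Y)=\lambda'(Y)=-1,\qquad\chi(Y)\le-1.
\]
If $\chi$ is a weight of $U$, we may take $\lambda=\chi$, and any weight not proportional to $\chi$ as $\lambda'$.
\end{lem}

\begin{proof}
The last assertion is clear. The weights of $U$ span $\af^*$. So in rank at least three we can choose $\chi,\lambda,\lambda'$ linearly independent, and the lemma follows.

In rank two, the indivisible restricted roots form a system of type $A_2$, $B_2$ or $G_2$. By $\mathfrak{sl}_2$-theory, the weights of a module form a saturated set of integral weights for this system. Every nonzero dominant weight lies above either a minuscule weight or the dominant short root in the dominance order \cite{Ste}. Call the Weyl orbits of these weights \emph{minimal}. Then the weights of $U$ include a minimal orbit $O$, and the convex hull of the Weyl orbit of $\chi$ contains a minimal orbit $O'$.

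We claim that there are independent $\lambda,\lambda'\in O$ and $\chi_0=s\lambda+t\lambda'\in O'$ with $s+t\ge1$. This is trivial if $O=O'$, which covers $G_2$. For $A_2$, the minimal orbits are $\{\varepsilon_i\}$, $\{-\varepsilon_i\}$ and the roots, where $\varepsilon_1+\varepsilon_2+\varepsilon_3=0$. We use the identities
\[
-\varepsilon_3=\varepsilon_1+\varepsilon_2,\qquad
\varepsilon_1-\varepsilon_3=2\varepsilon_1+\varepsilon_2,\qquad
\varepsilon_1=\tfrac23(\varepsilon_1-\varepsilon_2)+\tfrac13(\varepsilon_2-\varepsilon_3)
\]
and their negatives. For $B_2$, the minimal orbits are $\{\pm e_i\}$ and $\{\frac12(\pm e_1\pm e_2)\}$. We use
\[
e_1=\tfrac12(e_1+e_2)+\tfrac12(e_1-e_2),\qquad\tfrac12(e_1+e_2)=\tfrac12e_1+\tfrac12e_2 .
\]

Define $Y$ by $\lambda(Y)=\lambda'(Y)=-1$. Then $\chi_0(Y)\le-1$, so $(w\chi)(Y)\le-1$ for some $w$ in the Weyl group. Apply $w^{-1}$ to $Y$, $\lambda$ and $\lambda'$.
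\end{proof}

\begin{lem}\label{lem:prol}
Let $V$ be a $G$-module.
\begin{enumerate}
\item Let $U$ be irreducible with distinct weights $\lambda,\lambda'$. Let $D\subset V$ be a sum of weight spaces containing $V^\lambda$ and $V^{\lambda'}$. Suppose that $\eta\colon D\to\Hom_G(V,U)$ is linear and that $(\eta(v)w)^\mu=(\eta(w)v)^\mu$ for all $v,w\in D$ and $\mu\in\{\lambda,\lambda'\}$. Then $\eta=0$.
\item Suppose that $V$ has no nonzero fixed vector. If $\eta\colon V\to\End_G(V)$ is linear and $\eta(v)w=\eta(w)v$ for all $v,w$, then $\eta=0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $v\in D$ have weight $\nu$, and choose $\mu\in\{\lambda,\lambda'\}$ different from $\nu$. For $w\in V^\mu$ we have $\eta(v)w=(\eta(w)v)^\mu=0$. Thus $\eta(v)$ misses $U^\mu$. It is not onto, so it is zero.

(2) The symmetric map $s(v,w)=\eta(v)w$ commutes with $\g$ in each variable separately. Hence $XYs(v,w)=s(Xv,Yw)=YXs(v,w)$ for $X,Y\in\g$. So $\g=[\g,\g]$ kills the values of $s$.
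\end{proof}

\subsection{An oscillation estimate}

The next lemma is a variant of Campanato's criterion. We write $\osc$ for essential oscillation.

\begin{lem}\label{lem:osc}
Let $\beta\in(0,1)$, and let $w$ be a bounded measurable function on a ball $\Omega\subset\R^n$ of radius $R$. Suppose that
\[
\Big|\int w\,\partial_j\varphi\Big|\le\Theta\,s^{n+\beta}\|\nabla\varphi\|_\infty
\]
for all $j$ and all smooth $\varphi$ supported in a ball of radius $s$ contained in $\Omega$. Then $\osc_\Omega w\le C\Theta R^\beta$, where $C$ depends only on $n$ and $\beta$.
\end{lem}

\begin{proof}
By scaling, let $\Omega=B(0,1)$. Fix a smooth $\varphi$ of integral one supported in $B(0,\frac12)$. For $z\in\Omega$ and $0<s\le1$, put $z_s=(1-s)z$ and $\varphi_s(y)=s^{-n}\varphi((y-z_s)/s)$. Then $\partial_s\varphi_s$ is the divergence of the vector field
\[
\varphi_s(y)\big(z-(y-z_s)/s\big).
\]
This field is supported in $B(z_s,s)\subset\Omega$, and its gradient is $O(s^{-n-1})$. Thus $|\partial_s\int w\varphi_s|\le C\Theta s^{\beta-1}$. Integrating over $s$ gives $|w(z)-\int w\varphi|\le C\Theta/\beta$ at every Lebesgue point $z$.
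\end{proof}

\section{Proof of the main theorem}\label{sec:main}

In Section \ref{sec:rho} we turn the superrigidity representation into a H\"older field of representations on $TM$. This does not control the frame on the multiplicity spaces. The missing information is a measurable Riemannian metric $q$, and Sections \ref{sec:leaves}--\ref{sec:cont} prove that $q$ is continuous. Section \ref{sec:smooth} proves that the field of representations is smooth. The proof is completed in Section \ref{sec:rig}.

\subsection{A H\"older field of representations}\label{sec:rho}

\begin{prop}\label{prop:rho}
Suppose that alternative (1) of Theorem \ref{thm:main} fails. Then in Theorem \ref{thm:csr} we may take a single representation $\pi$, and it has no nonzero fixed vector. There are representations $\rho_x\colon G\to\GL(T_xM)$, all equivalent to $\pi$ and H\"older in $x$, such that $\rho_x=\sigma(x)\pi\sigma(x)^{-1}$ almost everywhere and
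\begin{equation}\label{eq:equiv}
D_x\gamma\,\rho_x(g)\,(D_x\gamma)^{-1}=\rho_{\gamma x}(\gamma g\gamma^{-1})\qquad(x\in M,\ \gamma\in\Gamma,\ g\in G).
\end{equation}
\end{prop}

\begin{proof}
Let $p_j$ be the projection onto $F_j$ along $E_j$, and let $p_{j,\gamma}$ be its image under $\alpha(\gamma)$. These are H\"older sections of $\End(TM)$. By Theorem \ref{thm:csr}, the Oseledets spaces of $\gamma_j$ at almost every $x$ are the images under $\sigma(x)$ of the sums of generalized eigenspaces of $\pi_{\iota(x)}(\gamma_j)$ of a given modulus. By domination, $F_j$ is the sum of the fastest of them. Therefore, almost everywhere,
\[
\sigma(x)^{-1}p_{j,\gamma}(x)\sigma(x)=\pi_\iota(\gamma)P_{j,\iota}\pi_\iota(\gamma)^{-1},\qquad\iota=\iota(x),
\]
where $P_{j,\iota}$ is a spectral projection as in Lemma \ref{lem:alg}, independent of $x$. By Borel density, the operators on the right generate the algebra $\Abb_\iota$ of that lemma.

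Let $\mathbb F$ be the free unital algebra on the symbols $(j,\gamma)$. An element $b\in\mathbb F$ defines a H\"older section $b(x)$ of $\End(TM)$. The function $\tr b(x)$ is continuous and takes finitely many values on a dense set, so it is constant. The trace form of the semisimple algebra $\Abb_\iota$ is nondegenerate. Hence the kernel of $\mathbb F\to\Abb_\iota$ is
\[
\{b:\tr(bb')=0\text{ for all }b'\in\mathbb F\},
\]
which does not depend on $\iota$. Its elements vanish almost everywhere on $M$, hence everywhere.

Thus all the $\Abb_\iota$ are identified with one algebra $\Abb$, and we obtain representations $R_x\colon\Abb\to\End(T_xM)$ that are H\"older in $x$. They have the same character, so they are equivalent. The identifications commute with $\Gamma$, hence with $G$, so they give a single map $\tau\colon\g\to\Abb$. Let $\rho_x$ be the representation of $G$ with derivative $R_x\circ\tau$. We have $D_x\gamma\,R_x(b)(D_x\gamma)^{-1}=R_{\gamma x}(\gamma\cdot b)$ by construction, and \eqref{eq:equiv} follows.

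Let $B_0$ be the bundle of $\rho$-fixed vectors, and let $B_1$ be its $\rho$-invariant complement. Both are H\"older and $\Gamma$-invariant. By Lemma \ref{lem:alg}, almost everywhere $B_0$ corresponds to the sum of the irreducible submodules on which all $P_{j,\iota}$ are scalar. It follows that the $p_j$ preserve $B_0$ and $B_1$, and that on $B_0$ they commute with one another and satisfy $p_{j,\gamma}=p_j$. These statements hold almost everywhere, and so everywhere by continuity.

If $B_0\ne0$, let $B$ be a nonzero joint eigenbundle of the $p_j$ in $B_0$, and let $B'$ be the sum of $B_1$ and the other joint eigenbundles. This gives alternative (1). So $B_0=0$, and Lemma \ref{lem:alg} gives $\tau=d\pi_\iota$ for every $\iota$. The $\pi_\iota$ are then equivalent. We make them equal by multiplying $\sigma$ by constant matrices.
\end{proof}

From now on we assume the conclusion of Proposition \ref{prop:rho}. Let $\beta\in(0,1)$ be a H\"older exponent of $\rho$. An \emph{intertwiner} is a linear map commuting with the relevant representations of $G$.

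Let $Z$ be the centralizer of $\pi(G)$ in $\GL(V)$. We may assume that all $K_\iota$ equal one maximal compact subgroup $K_0$ of $Z$. The invertible intertwiners $V\to T_xM$ form a H\"older principal $Z$-bundle $\Pcal$. So in each chart there are intertwiners $I_{xy}\colon T_xM\to T_yM$, continuous in $(x,y)$, with $I_{xy}=\Id+O(d(x,y)^\beta)$. By \eqref{eq:equiv},
\[
\kappa(\gamma,x)=D_x\gamma\,\rho_x(\gamma)^{-1}\colon T_xM\to T_{\gamma x}M
\]
is a $\beta$-H\"older cocycle of intertwiners.

Let $U_1,U_2,\dots$ be the distinct irreducible modules that occur in $V$. Let $T_i$ and $T^\lambda$ be the isotypic bundles and the weight bundles of $\rho$, and put $T_i^\lambda=T_i\cap T^\lambda$. All these bundles are H\"older.

Choose an inner product on $V$ that is invariant under $K_0$ and $\pi(L)$, and for which the subspaces corresponding to the $T_i^\lambda$ are orthogonal. Let $q_x$ be its image under $\sigma(x)$. Almost everywhere,
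\begin{equation}\label{eq:q}
\kappa(\gamma,x)\text{ is a $q$-isometry, and }\ |D_xa\,v|_q=e^{\lambda(a)}|v|_q\quad(a\in\Acal,\ v\in T^\lambda).
\end{equation}
Put $u(x)=\log\max(\|\sigma(x)\|,\|\sigma(x)^{-1}\|)$. For each $\gamma$, the function $u\circ\gamma-u$ is bounded. Hence $u(a^nx)=o(n)$ almost everywhere, for each $a\in\Acal$.

\subsection{The metric along stable manifolds}\label{sec:leaves}

The kernels of the nonzero weights of $V$ divide $\af$ into finitely many open \emph{chambers}. Call $a\in\Acal$ \emph{regular} if it lies in a chamber. For regular $a$, and $c>0$ such that $-c$ is not one of the numbers $\lambda(a)$, put
\[
D_{a,c}=\bigoplus_{\lambda(a)<-c}T^\lambda,
\]
and let $W_{a,c}(x)$ be the manifold given by (P1). For small $c$ we write $D_a$ and $S_a(x)$.

A point is \emph{typical} if it satisfies the countably many almost everywhere statements in use. By (P3), typical points are dense in $S_a(x)$ for almost every $x$.

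\begin{lem}\label{lem:hol}
Let $a$ be regular. For almost every $x$, there are invertible intertwiners $h^a_{xy}\colon T_xM\to T_yM$, continuous in $y\in S_a(x)$, with the following properties.
\begin{enumerate}
\item We have $h^a_{a^nx,a^ny}\,\kappa(a^n,x)=\kappa(a^n,y)\,h^a_{xy}$. Uniformly for $y$ in compact subsets of $W_{a,c}(x)$,
\[
h^a_{a^nx,a^ny}=\Id+O(e^{-\beta cn+o(n)}).
\]
\item The manifold $W_{a,c}(x)$ is tangent to $D_{a,c}$ at every point.
\item The continuous metric $q^a_y=(h^a_{xy})_*q_x$ equals $q_y$ at almost every point $y\in S_a(x)$. It satisfies \eqref{eq:q} at every point of the leaf, for all elements of $\Acal$.
\item The leaf $S_a(x)$ is complete for $q^a$. There is $\delta_a(x)>0$ such that, on the $q^a$-ball of radius $\delta_a(x)$ about $x$ in the leaf, the $q^a$-norm and the Riemannian norm differ by a factor at most $1/\delta_a(x)$. Moreover $\delta_a(b^nx)=e^{o(n)}$ for each $b\in\Acal$.
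\end{enumerate}
\end{lem}

\begin{proof}
Let $y\in W_{a,c}(x)$. For large $n$, put $\sigma_n=\sigma(a^nx)$ and $\sigma_n'=I_{a^nx,a^ny}\sigma_n$. The cocycle $\kappa$ is H\"older and $\|\sigma_n^{\pm1}\|=e^{o(n)}$. Hence there are $k_n\in K_0$ with
\[
\kappa(a,a^nx)\sigma_n=\sigma_{n+1}k_n,\qquad
\kappa(a,a^ny)\sigma'_n=\sigma'_{n+1}k_n\big(\Id+O(e^{-\beta cn+o(n)})\big).
\]
The errors are summable, so the limit
\[
h^a_{xy}=\lim_{n\to\infty}\kappa(a^n,y)^{-1}I_{a^nx,a^ny}\,\kappa(a^n,x)
\]
exists locally uniformly and satisfies (1).

By (1), $\|\kappa(a^n,y)^{\pm1}\|=e^{o(n)}$. So a nonzero vector of $T^\lambda(y)$ has forward exponent $\lambda(a)$. By (P1) the tangent space of $W_{a,c}(x)$ at $y$ lies in $D_{a,c}(y)$, and the dimensions agree. This proves (2).

Choose increasing compact sets on which $q$ is continuous, with measures tending to one. Almost every orbit visits one of them with frequency greater than $\frac12$. So two typical points $x,y$ of one leaf visit one of these sets simultaneously infinitely often. At those times $I_{a^nx,a^ny}$ is asymptotically a $q$-isometry, and therefore $h^a_{xy}$ is a $q$-isometry. The group $\Acal$ permutes the leaves, so (3) follows by continuity.

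Let $\delta_a(x)$ be half the supremum of those $\delta\le1$ for which the closed $q^a$-ball of radius $\delta$ about $x$ is compact and the two norms differ on it by a factor at most $1/\delta$. Each $b\in\Acal$ is uniformly bi-Lipschitz on leaves for both metrics. Hence $\log\delta_a\circ b-\log\delta_a$ is bounded, and $\delta_a(b^nx)=e^{o(n)}$. Since $a$ contracts $q^a$ exponentially along leaves, a large power of $a$ maps any given closed $q^a$-ball into a compact one. This proves (4).
\end{proof}

Completeness for $q^a$ does not imply completeness for the Riemannian metric. For an immersed submanifold $Y$, let $r_Y(y)$ be the supremum of those $R\le1$ for which the closed Riemannian ball of radius $R$ about $y$ in $Y$ is compact. This function is $1$-Lipschitz on $Y$. If $Y$ is a point, it equals $1$. We write $r_a(y)$ when $Y$ is the leaf of $S_a$ through $y$.

\begin{lem}\label{lem:inter}
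Let $a,b$ be regular, and put $D=D_a\cap D_{b,c}$. For almost every $x$, the following hold.
\begin{enumerate}
\item A Lipschitz curve in $S_a(x)$ that starts at $x$ and is tangent to $D$ is also a curve in $W_{b,c}(x)$. Along it, $q^a=q^b$.
\item The endpoints of these curves form an integral manifold $Y=Y_{a,b,c}(x)$ of $D$, immersed in both $S_a(x)$ and $W_{b,c}(x)$. It satisfies $r_Y(x)\ge r_a(x)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\ell$ be such a curve. For some $c'>c$, the $q^a$-length of $b^n\ell$ is $O(e^{-c'n})$. By Lemma \ref{lem:hol}(4), its Riemannian length is at most $e^{-c'n+o(n)}$. By (P2), for large $n$ the curve $b^n\ell$ lies in an embedded disc of $W_{b,c}(b^nx)$. So $\ell$ is a curve in $W_{b,c}(x)$.

By Egorov's theorem and recurrence, there is a sequence of times $n$ along which $u(b^nx)$ is bounded and the metrics $q^a$ are equicontinuous at the points $b^nx$. Along this sequence, $I_{b^nx,b^ny}$ is asymptotically a $q^a$-isometry for $y\in\ell$. The maps $\kappa(b^n,\cdot)$ are $q^a$-isometries. Hence $h^b_{xy}$ carries $q_x$ to $q^a_y$, which proves (1).

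Let $z\in Y$, and take small discs $S^z\subset S_a(x)$ and $W^z\subset W_{b,c}(x)$ about $z$. Choose coordinates $(x_0,x_1,x_2,x_3)$ centered at $z$ in which $D(z)$, $D_a(z)$ and $D_{b,c}(z)$ are the $x_0$-, $(x_0,x_1)$- and $(x_0,x_2)$-planes. On $S^z$, the coordinates $x_2,x_3$ are functions of $(x_0,x_1)$. On $W^z$, the coordinate $x_1$ is a function of $(x_0,x_2)$. By the implicit function theorem, near $z$ these equations define a smooth graph over the $x_0$-plane, and this graph contains $S^z\cap W^z$.

By Peano's theorem, every short segment from the origin in the $x_0$-plane lifts to a curve in $S^z$ tangent to $D$. By (1), the lift lies in $W^z$. So near $z$ the graph equals $S^z\cap W^z$, lies in $Y$, and is tangent to $D$. These graphs make $Y$ an integral manifold of $D$.

Finally, a curve in $Y$ that starts at $x$ and has length less than $r_a(x)$ has a limit $z$ in $S_a(x)$. By definition $z\in Y$, and by (1) the tail of the curve lies in $S^z\cap W^z$. So the curve converges in $Y$. Hence $r_Y(x)\ge r_a(x)$.
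\end{proof}

For small $c$ we write $Y_{a,b}$. Part (1) shows that $Y_{a,b}=Y_{b,a}$. It also shows that $S_a=S_b$ when $a$ and $b$ lie in the same chamber.

\subsection{A distortion estimate}

\begin{lem}\label{lem:exact}
Let $b$ be regular and $x$ typical. Let $\xi_x\colon T_xM\to U_i$ be an intertwiner, and put $\xi_y=\xi_x\circ(h^b_{xy})^{-1}$. If $\lambda$ is a weight of $U_i$ with
\[
-(1+\beta)c<\lambda(b)<-c,
\]
then the continuous $U_i^\lambda$-valued one-form $\xi^\lambda$ is exact on $W_{b,c}(x)$.
\end{lem}

\begin{proof}
Let $\ell$ be a piecewise $C^1$ loop in $W_{b,c}(x)$. Put $\xi^{(n)}_{b^ny}=\xi_y\circ\kappa(b^n,y)^{-1}$. The pullback of $\xi^{(n)}$ by $b^n$ is $b^n\cdot\xi$, where $b^n$ acts on the values in $U_i$.

The value of $\xi^{(n)}$ at $b^nx$ has norm at most $e^{o(n)}$. By Lemma \ref{lem:hol}(1), on $b^n\ell$ the form $\xi^{(n)}$ differs from this constant form by $O(e^{-\beta cn+o(n)})$. A constant form has integral zero on a loop, and $b^n\ell$ has length $O(e^{-cn})$. Therefore
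\[
b^n\cdot\int_\ell\xi=\int_{b^n\ell}\xi^{(n)}=O(e^{-(1+\beta)cn+o(n)}).
\]
On $U_i^\lambda$, the element $b^n$ multiplies a suitable norm by $e^{n\lambda(b)}$. So $\int_\ell\xi^\lambda=0$.
\end{proof}

Two exact components give an overdetermined system for $\xi$. The next lemma is an estimate of Korn type for this system. Its constants depend only on $\rho$, and not on the behavior of $q$.

\begin{lem}\label{lem:korn}
There are $t_0,C>0$ with the following property. Let $\lambda\neq\lambda'$ be weights of $U_i$. Let $Y$ be an integral manifold of a sum $D$ of weight bundles containing $T^\lambda$ and $T^{\lambda'}$. Let $\xi_y\colon T_yM\to U_i$ be a continuous field of intertwiners along $Y$ such that $\xi^\lambda$ and $\xi^{\lambda'}$ are exact on $Y$. If $x,y\in Y$ are at distance at most $t\le\min(t_0,r_Y(x)/4)$ in $Y$, then
\[
\|\xi_y-\xi_x\|\le Ct^\beta\|\xi_x\|.
\]
\end{lem}

\begin{proof}
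Use a chart that is isometric at $x$. Since $D$ is H\"older and $t$ is small, $Y$ contains a graph $\Phi$ over the closed ball $\Omega\subset D(x)$ of radius $2t$, and this graph contains $y$. Its derivative is determined by $D$, so it is uniformly $\beta$-H\"older.

Write $\xi_{\Phi(p)}=k(p)\circ I_{x\Phi(p)}^{-1}$, where $k(p)$ belongs to $N=\Hom_G(T_xM,U_i)$. Then $\Phi^*(\xi^\lambda,\xi^{\lambda'})=L_pk(p)$, where the linear maps
\[
L_p\colon N\to D(x)^*\otimes(U_i^\lambda\oplus U_i^{\lambda'})
\]
are uniformly $\beta$-H\"older in $p$.

For fixed $z\in\Omega$, the distribution $d(L_zk)$ is the image of $\nabla k$ under a constant linear map
\[
D(x)^*\otimes N\to\textstyle\bigwedge^2D(x)^*\otimes(U_i^\lambda\oplus U_i^{\lambda'}).
\]
For $z=0$ this map is injective, by Lemma \ref{lem:prol}(1). By compactness of $M$, for small $t_0$ it has a uniformly bounded left inverse $Q_z$ for every $z\in\Omega$. Since $d(Lk)=0$, we obtain
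\[
\nabla k=Q_z\,d\big((L_z-L)k\big).
\]
On $B(z,s)\subset\Omega$ we have $|(L_z-L)k|\le Cs^\beta\sup_\Omega|k|$. So the components of $k$ satisfy the hypothesis of Lemma \ref{lem:osc} with $\Theta=C\sup_\Omega|k|$. Hence $\osc_\Omega k\le Ct^\beta\sup_\Omega|k|$. For small $t_0$ this implies $\osc_\Omega k\le2Ct^\beta|k(0)|$, and the lemma follows.
\end{proof}

Call two nearby points $y,y'$ of a leaf of $S_a$ \emph{$(i,\varepsilon)$-close} if there is a $q^a$-isometric intertwiner $T_i(y)\to T_i(y')$ within $\varepsilon$ of the identity in a chart. Along a chain of points, the errors add up to a constant factor, as long as their sum is small. By continuity of $h^a$, a sufficiently small move within the leaf makes an arbitrarily small error.

Let $\chi$ be a weight of $V$ with $\chi(a)<0$. We say that $(i,\chi)$ is \emph{controlled on $S_a$} if there are $\eta,C>0$ such that the following holds for almost every $x$. Every curve in $S_a(x)$ that starts at $x$, is tangent to $T^\chi$, and has length $t\le\eta\,r_a(x)$ has $(i,Ct^\beta)$-close endpoints.

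Given $(i,\chi)$, choose $\lambda,\lambda'$ by Lemma \ref{lem:window}. Since $\Acal$ meets every open cone, there are a regular $b\in\Acal$ and $c>0$ with
\begin{equation}\label{eq:window}
-(1+\beta)c<\lambda(b),\lambda'(b)<-c,\qquad\chi(b)<-c.
\end{equation}

\begin{lem}\label{lem:control}
Let $\lambda,\lambda',b,c$ be as in \eqref{eq:window}. Then $(i,\chi)$ is controlled on $S_a$ in each of the following cases.
\begin{enumerate}
\item $\lambda(a)<0$ and $\lambda'(a)<0$.
\item $r_b\ge\eta\,r_a$ almost everywhere, for some $\eta>0$.
\end{enumerate}
\end{lem}

\begin{proof}
Take $Y=Y_{a,b,c}(x)$ in the first case, and $Y=Y_{b,b,c}(x)$ in the second. In both cases $TY$ contains $T^\lambda$, $T^{\lambda'}$ and $T^\chi$. By Lemma \ref{lem:inter}, $r_Y(x)$ is at least a fixed multiple of $r_a(x)$. By the same lemma, the curve in question lies in $Y$, and $q^a=q^b$ along it.

Let $y$ be its endpoint. Lemmas \ref{lem:exact} and \ref{lem:korn} give
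\[
\|\xi_x\circ(h^b_{xy})^{-1}-\xi_x\|\le Ct^\beta\|\xi_x\|
\]
for every intertwiner $\xi_x\colon T_xM\to U_i$. These intertwiners separate the vectors of $T_i(x)$. So the restriction of the isometry $h^b_{xy}$ to $T_i$ is within $O(t^\beta)$ of the identity.
\end{proof}

\subsection{Stable manifolds have uniform size}

\begin{lem}\label{lem:ext}
Let $\Sigma(x)$ be either $Y_{a,a'}(x)$, for a regular $a'$, or the point $x$. Let $D$ be the corresponding bundle, that is, $D_a\cap D_{a'}$ or $0$. Suppose that $(i,\chi)$ is controlled on $S_a$ whenever $T_i^\chi$ is contained in $D_a$ but not in $D$. Then there is $\eta>0$ such that $r_a(x)\ge\eta\,r_{\Sigma(x)}(x)$ almost everywhere.
\end{lem}

\begin{proof}
Fix a typical $x$ and write $S=S_a(x)$. After a uniformly bounded linear change of chart, the spaces $T_i^\chi(x)$ are orthogonal. Write $D_a(x)=D(x)\oplus D'(x)$, where $D'$ is a sum of weight bundles, and use coordinates $(v,w)$ accordingly.

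Fix a small $\varepsilon>0$. Put $R=\eta_1r_{\Sigma(x)}(x)$, with $\eta_1$ so small that all the bundles $T_i^\chi$ are $\varepsilon$-close to constant within distance $10R$ of $x$. In this region, the projection $\pr\colon S\to D_a(x)$ is a local diffeomorphism with derivative close to an isometry. The manifold $\Sigma(x)$ contains a disc that projects to a graph $w=g(v)$, $|v|\le2R$, of slope $O(\varepsilon)$. We replace the coordinate $w$ by $w-g(v)$.

For $0<\tau\le R$, consider the convex set
\[
\Omega_\tau=\{f<1\},\qquad f(v,w)=|v|/R+|w|/\tau.
\]
Call $\tau$ \emph{good} if $\pr$ has a continuous right inverse $\Phi\colon\Omega_\tau\to S$ with $\Phi(0)=x$. Such an inverse is unique and Lipschitz. Small $\tau$ are good, because the disc in $\Sigma(x)$ is compact. The supremum $\tau$ of the good values is good, by uniqueness.

We claim that $\Phi(\Omega_\tau)$ is relatively compact in $S$. Granting this, $\Phi$ extends to the closure of $\Omega_\tau$, and then to a neighborhood of the closure. This forces $\tau=R$, so $r_a(x)$ is at least a fixed multiple of $R$, as required.

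It suffices to prove the claim near each $z\in\partial\Omega_\tau$. If $w(z)=0$, then near $z$ the map $\Phi$ agrees with the local inverse of $\pr$ at the corresponding point of $\Sigma(x)$, and we are done.

Suppose that $w(z)\neq0$. Choose $T_i^\chi(x)\subset D'(x)$ in which $w(z)$ has a component of norm at least $|w(z)|/\sqrt d$. Let $e$ be the unit vector opposite to this component. Project $e$ to $T_i^\chi$ to get a continuous vector field $\bar e$ on $S$. In our coordinates, $\bar e=e+O(\varepsilon)$.

Put $\Delta=\tau(1-f)$. Since $\tau\le R$, the function $\Delta$ is $2$-Lipschitz, so $r_a(\Phi(p))\ge\Delta(p)/4$. On a small ball $B(z,\delta)$, the function $\Delta$ increases along the integral curves of $\bar e$ at a rate at least $1/(4\sqrt d)$.

Let $p_0\in\Omega_\tau$ be very near $z$, with $\Phi(p_0)$ typical. Given $p_j$, follow an integral curve of $\bar e$ for time $t_j=\eta_2\Delta(p_j)$, where $\eta_2$ is a small constant. Then move an arbitrarily small distance to a point $p_{j+1}$ with typical image. The numbers $\Delta(p_j)$ increase geometrically. Stop when they first exceed $\delta'$, a small fixed multiple of $\delta$. The path stays in $B(z,\delta)$, and
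\[
\sum_jt_j=O(\delta'),\qquad\sum_jt_j^\beta=O(\delta'^\beta).
\]

Since $(i,\chi)$ is controlled, every point of the path is $(i,O(\delta'^\beta))$-close to its endpoint. The endpoint lies in the compact set $\Phi(\{\Delta\ge\delta'\})$, on which $q^a$ is bounded. So $q^a|_{T_i}$ is bounded along the path, independently of $p_0$. Apart from the small moves, the path is tangent to $T_i$. Hence $\Phi(p_0)$ lies at bounded $q^a$-distance from a fixed compact set. Such points $p_0$ are dense near $z$, and $S$ is complete for $q^a$. This proves the claim.
\end{proof}

\begin{prop}\label{prop:leaf}
Let $a$ be regular. There are $t_1,C>0$ such that the following holds for almost every $x$. We have $r_a\ge t_1$ on $S_a(x)$. If $y,y'\in S_a(x)$ are at leaf distance $t\le t_1$, then there is a $q^a$-isometric intertwiner $T_yM\to T_{y'}M$ within $Ct^\beta$ of the identity.
\end{prop}

\begin{proof}
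First let $a$ and $a'$ lie in chambers that share a face of codimension one. Let $Y_0$ be a point in the relative interior of this face. It is nonzero because the rank is at least two.

Suppose that $0\neq T_i^\chi$ is contained in $D_a$ but not in $D_{a'}$. Then $\chi(Y_0)=0$. The element $Y_0$ acts nontrivially on $U_i$ with trace zero, so $U_i$ has a weight $\lambda'$ with $\lambda'(Y_0)<0$. This weight is not proportional to $\chi$, and $\lambda'(a)<0$. By Lemma \ref{lem:control}(1) with $\lambda=\chi$, the pair $(i,\chi)$ is controlled on $S_a$. Lemmas \ref{lem:ext} and \ref{lem:inter} now give, almost everywhere,
\[
r_a\ge\eta\,r_{Y_{a,a'}}=\eta\,r_{Y_{a',a}}\ge\eta\,r_{a'}.
\]

Any two chambers are joined by a chain of adjacent ones. So all the functions $r_a$ are comparable almost everywhere. By Lemma \ref{lem:control}(2), every pair $(i,\chi)$ with $\chi(a)<0$ is controlled on $S_a$. Lemma \ref{lem:ext} with $\Sigma(x)=\{x\}$ then bounds $r_a$ below almost everywhere. By continuity, the bound holds at every point of almost every leaf.

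Now let $y,y'$ be at small leaf distance $t$. Decompose the displacement from $y$ to $y'$ into its weight components. Follow, one after another, integral curves of the projections of these components to the bundles $T^\chi$, moving slightly to a typical point before each step. We reach a point that is $(i,O(t^\beta))$-close to $y$ for every $i$, and whose leaf distance from $y'$ is $O(t^{1+\beta})\le t/2$. Repeating this and summing a geometric series shows that $y$ and $y'$ are $(i,O(t^\beta))$-close for every $i$. Take the direct sum of the resulting isometries.
\end{proof}

\subsection{Continuity of the metric}\label{sec:cont}

\begin{prop}\label{prop:cont}
The metric $q$ agrees almost everywhere with a continuous Riemannian metric.
\end{prop}

\begin{proof}
Fix a regular $a$. Since $\pi$ has no fixed vector, the $G$-translates of the sum of the weight spaces with $\lambda(a)<0$ span $V$. By Borel density, there are finitely many laminations $\gamma S_a$, $\gamma\in\Gamma$, whose tangent bundles $\rho(\gamma)D_a$ span $TM$ at every point. Proposition \ref{prop:leaf} holds for each of them, as one sees by conjugating the intertwiners with $\kappa(\gamma,\cdot)$.

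The Jacobian of $a$ along $S_a$ with respect to $q^a$ is constant. By (P3) and recurrence, the conditional measures of $m$ are therefore proportional to the $q^a$-volume of the leaves. By Proposition \ref{prop:leaf}, the logarithms of their densities are uniformly $\beta$-H\"older along leaves. The same is then true for $\gamma S_a$.

\emph{Claim.} Let $w$ be a bounded measurable function on $M$. Suppose that $|w(y)-w(y')|\le C_0t^\beta$ whenever $y,y'$ are typical points at small leaf distance $t$ in one of these laminations. Then $w$ agrees almost everywhere with a $\beta$-H\"older function, whose H\"older constant is bounded in terms of $C_0$ and independently of $\sup|w|$.

Let $\Omega$ be a coordinate ball of small radius $R$, and let $\bar w$ be in the essential range of $w$ on $\Omega$. Let $\varphi$ be supported in $B(z,s)\subset\Omega$. Let $e$ be a unit vector in the tangent plane $D(z)$ of one of the laminations.

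By Proposition \ref{prop:leaf}, almost every point of $B(z,s)$ lies on a plaque that is a graph $\Phi$ over the ball of radius $2s$ in $D(z)$, with slope $O(s^\beta)$. These plaques form a measurable partition of a set of measure $O(s^d)$. On a typical plaque we have the following estimates.
\begin{itemize}
\item The conditional probability is $1+O(s^\beta)$ times normalized Lebesgue measure in the parameter.
\item The density of $m$ in the chart is constant up to a factor $1+O(s)$.
\item We have $w=w_0+O(s^\beta)$ for a constant $w_0$ with $|w_0-\bar w|\le\osc_\Omega w$.
\item We have $(\partial_e\varphi)\circ\Phi=\partial_e(\varphi\circ\Phi)+O(s^\beta\|\nabla\varphi\|_\infty)$.
\end{itemize}
The function $\varphi\circ\Phi$ has compact support, so $\int\partial_e(\varphi\circ\Phi)=0$. Integrating over the plaques gives
\[
\Big|\int w\,\partial_e\varphi\Big|=\Big|\int(w-\bar w)\,\partial_e\varphi\Big|\le C(1+\osc_\Omega w)\,s^{d+\beta}\|\nabla\varphi\|_\infty .
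\]
The planes $D(z)$ span $T_zM$ uniformly, so this holds for every unit vector $e$. Lemma \ref{lem:osc} gives $\osc_\Omega w\le CR^\beta(1+\osc_\Omega w)$. For small $R$ we conclude that $\osc_\Omega w\le2CR^\beta$, which proves the claim.

By Proposition \ref{prop:leaf}, the claim applies to $\min(u,n)$ with a constant $C_0$ independent of $n$. Since $u$ is finite almost everywhere and $M$ is connected, $u$ is essentially bounded. Thus $q$ is uniformly comparable to the Riemannian metric. Proposition \ref{prop:leaf} now shows that the claim applies to $q(X,X)$ for every smooth vector field $X$. This proves the proposition.
\end{proof}

We now write $q$ for the continuous metric. Then \eqref{eq:q} holds at every point. Let $P_0\subset\Pcal$ be the set of isometric intertwiners $V\to(T_xM,q_x)$. It is compact and projects onto a dense subset of $M$, hence onto $M$. The group $Z$ acts properly on the space of inner products on $V$, and the stabilizer of ours is $K_0$. So $P_0$ is a continuous principal $K_0$-bundle. It is invariant under the action of $\Gamma$ on $\Pcal$ given by
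\begin{equation}\label{eq:action}
\gamma\cdot p=D_x\gamma\circ p\circ\pi(\gamma)^{-1}.
\end{equation}

\subsection{Smoothness of the field of representations}\label{sec:smooth}

We use the following observation of Rauch and Taylor \cite{RT}; see also \cite{FKS}. Let $\Wcal$ be a strong unstable foliation, and let $w$ be a bounded function that is smooth along $\Wcal$. Then a covector that does not annihilate $T\Wcal$ is not in the wave front set of $w$. To see this, disintegrate the localized Fourier integral of $w$ along plaques and integrate by parts on each plaque.

\begin{prop}\label{prop:smooth}
The representation $\rho_x$ depends smoothly on $x$.
\end{prop}

\begin{proof}
Choose a regular $a\in\Acal$ on which distinct weights take distinct values. For $c\in\R$, put $V^{>c}=\bigoplus_{\lambda(a)>c}V^\lambda$, and let $T^{>c}$ be the corresponding bundle. By \eqref{eq:q}, $T^{>0}$ is uniformly expanded and is tangent to a strong unstable foliation $\Wcal$. Fix $c$ such that $T^{>c}$ is nonzero and proper, and let $l$ be its rank. It is the dominating bundle of a dominated splitting for $a$, so it is smooth along $\Wcal$.

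Let $\omega$ and $\omega'$ be the unit $l$-vectors of $T^{>c}$ for $q$ and for the Riemannian metric. Both are defined up to sign, and $\omega=\pm e^\phi\omega'$ with $\phi$ continuous. Let $\psi$ be the logarithm of the Riemannian Jacobian of $a$ on $T^{>c}$. The $q$-Jacobian is constant, so for $y\in\Wcal(x)$,
\[
\phi(y)-\phi(x)=\sum_{n\ge1}\big(\psi(a^{-n}y)-\psi(a^{-n}x)\big).
\]
The function $\psi$ is smooth along $\Wcal$, and the leafwise derivatives of $a^{-n}$ decay exponentially. Hence $\omega$ is smooth along $\Wcal$.

Let $s$ be a continuous local section of $P_0$. Each $w\in\bigwedge^lV$ gives a continuous local section $sw$ of $\bigwedge^lTM$, which depends linearly on $w$. Let $w_0$ be a unit $l$-vector of $V^{>c}$, so that $sw_0=\pm\omega$. The group $K_0$ preserves $w_0$ up to sign, and $P_0$ is invariant under \eqref{eq:action}. Therefore
\[
s\,\pi(\gamma)w_0=\pm\gamma_*\omega\qquad(\gamma\in\Gamma).
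\]
This section is smooth along the foliation $\gamma\Wcal$, whose tangent bundle is $s\,\pi(\gamma)V^{>0}$.

Fix a point $x$ and a nonzero covector $\zeta\in T^*_xM$. The set
\[
O=\{g\in G:\zeta\text{ does not annihilate }s(x)\pi(g)V^{>0}\}
\]
is Zariski open. It is nonempty because the translates of $V^{>0}$ span $V$. For $\gamma\in\Gamma\cap O$, the covector $\zeta$ is not in the wave front set of $s\,\pi(\gamma)w_0$. Since $\Gamma\cap O$ is Zariski dense, $w_0$ is a finite linear combination of the vectors $\pi(\gamma)w_0$ with $\gamma\in\Gamma\cap O$. So $\zeta$ is not in the wave front set of $sw_0$. As $x$ and $\zeta$ were arbitrary, $sw_0$ is smooth. Thus $T^{>c}$ is smooth.

The same argument applies to $a^{-1}$. Intersecting the resulting bundles, we find that every $T^\lambda$ is smooth. So $d\rho(Y)$ is smooth for $Y\in\af$. By \eqref{eq:equiv}, so is $d\rho(\Ad(\gamma)Y)$ for $\gamma\in\Gamma$, and these elements span $\g$.
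\end{proof}

\section{Global rigidity}\label{sec:rig}

We finish the proof of Theorem \ref{thm:main} by the classical method of an invariant coframe. Related constructions appear in \cite{LM,RHW}.

\subsection{An invariant connection}

By Proposition \ref{prop:smooth}, $\Pcal$ is a smooth principal $Z$-bundle of frames. The action \eqref{eq:action} is smooth and commutes with $Z$. The solder form $\theta$ satisfies $\gamma^*\theta=\pi(\gamma)\theta$.

Let $\zf=\End_G(V)$ be the Lie algebra of $Z$. By Lemma \ref{lem:prol}(2), antisymmetrization embeds $V^*\otimes\zf$ in $\bigwedge^2V^*\otimes V$. The group $G\times Z$ is reductive, so the image has an invariant complement. There is a unique connection on $\Pcal$ whose torsion takes values in this complement. By uniqueness it is $\Gamma$-invariant.

We claim that $q$ is parallel. Parallel transport commutes with $\rho$ and with the derivative of the action, so it commutes with $\kappa$. Let $\ell$ be a curve in a leaf of $\gamma\Wcal$, and put $g=\gamma a^{-1}\gamma^{-1}$, with $a$ and $\Wcal$ as in Section \ref{sec:smooth}. Since $\kappa$ is a $q$-isometry, transport along $\ell$ has the same $q$-distortion as transport along $g^n\ell$. The length of $g^n\ell$ tends to zero and $q$ is continuous. So transport along $\ell$ is an isometry.

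The foliations $\gamma\Wcal$ are smooth and their tangent bundles span $TM$. Hence $q$ is smooth and parallel. Thus $P_0$ is a smooth compact $\Gamma$-invariant principal $K_0$-bundle, and the connection restricts to it.

\subsection{The homogeneous structure}

Let $\kf_0$ be the Lie algebra of $K_0$. Put $\mathfrak v=V\oplus\kf_0$, with $G$ acting trivially on $\kf_0$. The solder form and the connection form give a coframe $\vartheta\colon TP_0\to\mathfrak v$ with $\gamma^*\vartheta=\gamma\cdot\vartheta$. Let $X_v$, $v\in\mathfrak v$, be the dual vector fields. Define
\[
\mathsf c\colon P_0\to\Hom\big(\textstyle\bigwedge^2\mathfrak v,\mathfrak v\big),\qquad\mathsf c(p)(v,w)=\vartheta_p([X_v,X_w]).
\]
This map is bounded and $\Gamma$-equivariant. By \eqref{eq:bounded}, it takes values in the space $\mathcal F$ of $G$-fixed vectors. In particular it is $\Gamma$-invariant.

The horizontal derivative of $\mathsf c$ is then a bounded equivariant map $P_0\to V^*\otimes\mathcal F$. This module has no nonzero fixed vector, so the derivative vanishes by \eqref{eq:bounded}. Thus $\mathsf c$ is constant on horizontal curves. It is also $K_0$-equivariant, and $M$ is connected. So its image is a single $K_0$-orbit.

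Choose $\mathsf c_0$ in this orbit, and let $K_1$ be its stabilizer, with Lie algebra $\kf_1$. Then $P=\mathsf c^{-1}(\mathsf c_0)$ is a compact $\Gamma$-invariant principal $K_1$-bundle over $M$. The fields $X_v$ with $v\in V\oplus\kf_1$ are tangent to $P$ and frame it, and their brackets have constant coefficients. So they form a Lie algebra $\hf$ of complete vector fields on $P$, normalized by $\Gamma$ and by $K_1$.

Let $P'$ be a component of $P$, and let $K$ be its stabilizer in $K_1$. The simply connected group $H$ with Lie algebra $\hf$ acts transitively and locally freely on $P'$. Hence $P'=H/\Lambda$ for a cocompact lattice $\Lambda$, and $M$ is the quotient of $P'$ by the free action of $K$.

A diffeomorphism of $H/\Lambda$ that normalizes $\hf$ normalizes the action of $H$, so it is affine. This applies to the elements of $K$. For $\gamma\in\Gamma$, choose $k\in K_1$ with $(\gamma P')k=P'$. The map $p\mapsto(\gamma\cdot p)k$ of $P'$ covers $\alpha(\gamma)$ and normalizes both $\hf$ and $K$. So $\alpha$ is algebraic, and Theorem \ref{thm:main} is proved. \qed

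\subsection{Proofs of the corollaries}

Corollary \ref{coro:intro} is the case $k=1$ of Theorem \ref{thm:main}. For Corollary \ref{coro:main}, we assume that alternative (1) holds and derive a contradiction in each case.

The map $\gamma\mapsto\int\log\Jac(D\gamma|_B)\,dm$ is a continuous homomorphism $\Gamma\to\R$. It vanishes because $\Gamma$ has property (T). So for each element, the exponents on $B$ cannot be all negative almost everywhere, and they cannot be all positive almost everywhere. This settles (c).

In case (a), it follows that $B$ lies in no $E_j$. Then every $E_j$ lies in $B'$, which contradicts $\sum_jE_j=TM$.

In case (b), apply Theorem \ref{thm:main} to the two splittings $E^s\oplus(E^c\oplus E^u)$ and $(E^s\oplus E^c)\oplus E^u$ of the Anosov element. The bundle $B$ lies in neither $E^s$ nor $E^u$, so $B\subset E^c$. Let $e_x\colon\g\to T_xM$ be the derivative of the orbit map. The subspaces $\ker e_x$ and $e_x^{-1}(B_x)$ depend measurably and equivariantly on $x$. A $G$-invariant probability on a Grassmannian of $\g$ is supported on fixed points, so both subspaces are ideals almost everywhere. Since $0\ne B_x\subset e_x(\g)$, they are distinct, and hence they equal $0$ and $\g$. This gives $\dim B\ge\dim\g>\dim Z_G(A)\ge\dim E^c$, which is absurd.

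In case (d), apply cocycle superrigidity to $B$ and $B'$ separately. Both have rank less than $d$, so the resulting representations are trivial. All Lyapunov exponents then vanish almost everywhere, which contradicts domination. \qed

\end{document}
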